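\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbf R}
\newcommand{\Z}{\mathbf Z}
\newcommand{\E}{\mathbf E}
\newcommand{\av}[1]{\langle #1\rangle}
\renewcommand{\Re}{\operatorname{Re}}

\begin{document}

\title{Non-Gaussian critical behaviour of long-range XY and Heisenberg models}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study classical XY and Heisenberg ferromagnets on $\Z^d$ with couplings of order $|x|^{-d-\alpha}$, for all $d/2<\alpha<d$ and without any small parameter. In one dimension we prove the Fisher--Ma--Nickel prediction $\delta=(1+\alpha)/(1-\alpha)$, determine the equation of state up to constants, and show that critical block spins are non-Gaussian uniformly in the scale. We also prove that the transition of the XY chain is sharp. In two dimensions we prove that the critical spin field has no nonzero Gaussian scaling limit under any power-law normalization. The proofs combine the Lee--Yang theorem with Ward identities for local rotations.
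\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Consider unit vectors $\sigma_x=(\sigma^1_x,\dots,\sigma^N_x)\in\R^N$, indexed by $x\in\Z^d$, with the formal Gibbs weight
\begin{equation}\label{e:model}
\exp\Big(\frac\beta2\sum_{x,y}J(x-y)\,\sigma_x\cdot\sigma_y+h\sum_x\sigma^1_x\Big).
\end{equation}
We take $N=2$, the XY model, or $N=3$, the classical Heisenberg model. The coupling $J$ is even, $J(0)=0$, and
\begin{equation}\label{e:J}
c_J|x|^{-d-\alpha}\le J(x)\le C_J|x|^{-d-\alpha}\quad(x\ne0),\qquad \frac d2<\alpha<d,
\end{equation}
where $c_J>0$ and $|x|$ is the maximum norm. No other regularity is assumed.

Fisher, Ma and Nickel \cite{FMN} predicted in 1972 that the critical point ceases to be Gaussian when $\alpha$ exceeds $d/2$, while two of its exponents remain explicit:
\begin{equation}\label{e:FMN}
\eta=2-\alpha,\qquad \delta=\frac{d+\alpha}{d-\alpha}.
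\end{equation}
That is, the critical two-point function summed over a ball of radius $R$ should grow like $R^{\alpha}$, and the critical magnetization should vanish like $h^{1/\delta}$. For $d=1$ this is expected in the whole range \eqref{e:J}. In higher dimensions it is expected up to a crossover value of $\alpha$, beyond which the model behaves like a short-range one \cite{Sak}.

There are two difficulties. The first is that the value of $\delta$ in \eqref{e:FMN} expresses hyperscaling. A lower bound on the magnetization in terms of the two-point function holds in every dimension \cite{BG,Fisher}. The matching upper bound fails above the upper critical dimension, so its proof must detect the condition $d<2\alpha$. The second difficulty is the continuous symmetry. The Ising switching lemma is not available, and for $N=3$ we cannot appeal to monotonicity of correlations in the couplings.

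We explain our approach in a simplified situation. Let $p(h)$ be the pressure, and set
\begin{equation}\label{e:W}
W(s)=\sup_{h\in\R}\Big(p(h)-\frac{h^2}{2s}\Big)\quad(s>0),\qquad W(0)=p(0).
\end{equation}
This is the pressure after adding a Curie--Weiss interaction of strength $s$. Suppose that our model were itself a ferromagnet plus a Curie--Weiss interaction of strength $t$. Then $W(s)=V(t+s)$, where $V$ is the transform \eqref{e:W} for that ferromagnet. The Lee--Yang theorem implies that $b\mapsto b^2V'(b)$ is convex. In the absence of spontaneous magnetization $V'(t)=0$, so $W(s)-W(0)=O(s^2)$, which corresponds to $\delta\le3$.

The model \eqref{e:model} contains no Curie--Weiss term. For every $r$, however, it contains a positive definite interaction of range $r$ and total strength $t\asymp r^{-\alpha}$. We show that replacing this interaction by a Curie--Weiss term changes the pressure by $O(r^{-d})=O(t^{d/\alpha})$. Using this at all scales gives $W(s)-W(0)=O(s^{d/\alpha})$ when $d/\alpha<2$, which is the hyperscaling bound.

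The remaining arguments use the gauge transformations that rotate $\sigma_x$ by an angle depending on $x$. They preserve the product of the uniform measures on the spheres, and therefore give Ward identities. One such identity yields the lower bounds. A second, in a system of two replicas, yields sharpness. A third shows that in the plane a Gaussian limit would be too rigid under local rotations.

\subsection*{Main results}

Let $\Lambda_n=(\Z/n\Z)^d$, with couplings $J_n(x)=\sum_zJ(x+nz)$. Let $p_n(\beta,h)$ be the logarithm of the partition function divided by $|\Lambda_n|$. The limit $p=\lim_np_n$ exists. It is continuous in $\beta$, and it is even, convex and $1$-Lipschitz in $h$. With $\partial_h^+$ the right derivative, define
\[
m(\beta,h)=\partial^+_hp(\beta,h),\qquad m^*(\beta)=m(\beta,0),\qquad
\chi(\beta)=\lim_{h\downarrow0}\frac{m(\beta,h)}h,
\]
and $\beta_c=\inf\{\beta:m^*(\beta)>0\}$. The limit defining $\chi$ exists by Lemma~\ref{lem:zeros}. It is infinite if $m^*(\beta)>0$.

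A \emph{periodic state} $\av\cdot$ is any subsequential weak limit of the torus measures at $h=0$. In such a state we write
\[
G(x)=\av{\sigma^1_0\sigma^1_x},\qquad \chi_R=\sum_{|x|\le R}G(x),\qquad
S_R=\sum_{x\in\{0,\dots,R-1\}^d}\sigma_x^1,\qquad X_R=\frac{S_R}{R^{(d+\alpha)/2}}.
\]
From now on $\delta$ denotes the number in \eqref{e:FMN}. Constants $c,C$, and those implicit in $\asymp$, are positive and may depend on $d,\alpha,N,J$ and on a fixed compact interval of values of $\beta$ in $(0,\infty)$. They do not depend on the periodic state.

\begin{theorem}\label{theo:upper}
Let $d\ge1$ and $N\in\{2,3\}$, and assume \eqref{e:J}. Then $0<\beta_c<\infty$, $m^*(\beta_c)=0$, and
\begin{equation}\label{e:upper}
m(\beta,h)\le C\big(m^*(\beta)+h^{1/\delta}\big)\qquad(h>0).
\end{equation}
In every periodic state with $\beta\le\beta_c$,
\begin{equation}\label{e:laplace}
\log\av{e^{\lambda X_R}}\le C|\lambda|^{2d/(d+\alpha)}\qquad(R\ge1,\ \lambda\in\R).
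\end{equation}
In particular, no subsequence of $X_R$ converges in law to a nondegenerate Gaussian.
\end{theorem}

In one dimension these bounds are attained.

\begin{theorem}\label{theo:chain}
Let $d=1$, $1/2<\alpha<1$ and $N\in\{2,3\}$. Then
\begin{equation}\label{e:eos}
m(\beta,h)\asymp m^*(\beta)+\min\big\{\chi(\beta)h,\ h^{1/\delta}\big\}\qquad(0<h\le1).
\end{equation}
At $\beta=\beta_c$, in every periodic state,
\begin{equation}\label{e:exponents}
m(\beta_c,h)\asymp h^{\frac{1-\alpha}{1+\alpha}},\qquad \chi_R\asymp R^\alpha,\qquad
\log\av{e^{\lambda X_R}}\asymp\lambda^{\frac2{1+\alpha}}
\end{equation}
for $0<h\le1$, $R\ge1$ and $1\le\lambda\le R^{(1+\alpha)/2}$. Moreover, for all $R\ge1$,
\begin{equation}\label{e:binder}
\av{X_R^2}\asymp1,\qquad 3-\frac{\av{X_R^4}}{\av{X_R^2}^2}\ge c.
\end{equation}
Thus the critical block spins are tight, and all their limit points are nondegenerate and non-Gaussian.
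\end{theorem}

For the XY chain we also exclude an intermediate phase with infinite susceptibility and no magnetization.

\begin{theorem}\label{theo:sharp}
Let $d=1$, $1/2<\alpha<1$ and $N=2$. Then $\chi(\beta)<\infty$ for every $\beta<\beta_c$.
\end{theorem}

In two dimensions we do not determine $\eta$, but we exclude Gaussian limits whatever its value. For $\Delta\in\R$, real $R\ge1$ and a Schwartz function $f$ on $\R^2$, let
\[
\Phi_R^i(f)=R^{\Delta-2}\sum_{x\in\Z^2}f(x/R)\,\sigma_x^i .
\]

\begin{theorem}\label{theo:plane}
Let $d=2$, $1<\alpha<2$ and $N\in\{2,3\}$. Fix a periodic state at $\beta_c$ and any $\Delta\in\R$. If the finite-dimensional distributions of $(\Phi^i_R(f))_{i,f}$ converge as $R\to\infty$ to those of a Gaussian family, then that family is identically zero.
\end{theorem}

\begin{remark}
The position of the crossover for the planar XY model is debated; compare \cite{GDRT} and \cite{XYZFD}. Theorem~\ref{theo:plane} holds on both sides of it, wherever it lies.
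\end{remark}

We now describe earlier work. Order at low temperature for long-range vector models was proved in \cite{KP,FILS}. Mean-field behaviour of long-range Ising models was studied in \cite{AF,Panis}. Below the upper critical dimension, non-Gaussian fixed points were constructed for small $2\alpha-d$ in hierarchical models \cite{BS} and in Euclidean ones \cite{BMS}. For the $N$-component $|\varphi|^4$ lattice model, Slade \cite{Slade} computed the susceptibility and specific heat exponents to first order in $2\alpha-d$, and Lohmann, Slade and Wallace \cite{LSW} proved $\eta=2-\alpha$. These two results require both $2\alpha-d$ and the quartic coupling to be small. They do not cover spins of fixed length.

The closest non-perturbative work is that of Hutchcroft \cite{Hutch} on long-range percolation, where the analogue of \eqref{e:FMN} is proved for $d/3<\alpha<1$. The strategy of cutting off the interaction at a varying scale, and showing that a mean-field recursion cannot persist below the upper critical dimension, comes from that paper. Our implementation is different, since it uses pressures and Lee--Yang zeros in place of cluster volumes. Scaling relations for the nearest-neighbour Ising model on $\Z^3$ were recently obtained in \cite{LMX} with random clusters and random currents.

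Several ingredients are classical. The comparison of a long-range term with a Curie--Weiss term is a quantitative form of the Lebowitz--Penrose limit \cite{LP}. The moment bounds derived from Lee--Yang zeros are Newman's \cite{Newman}. The derivation of Simon's inequality from a Ward identity is due to Aizenman and Simon \cite{AS}. Inequality \eqref{e:Bog} is Mermin's classical Bogoliubov inequality \cite{Mermin}. Section~\ref{sec:sharp} uses Ginibre's duplicated variables \cite{Ginibre}; the positivity of the resulting quadratic form has also been exploited in \cite{MMP,Li}.

\section{Correlation inequalities and Lee--Yang zeros}

\subsection{Classical results}

A \emph{ferromagnet} on a finite set $\Lambda$ is specified by a real symmetric matrix $I$ with $I_{xy}\ge0$ for $x\ne y$. Its partition function in the field $\phi=(\phi_x)$ is
\[
Z(\phi)=\int\exp\Big(\frac12\sum_{x,y}I_{xy}\,\sigma_x\cdot\sigma_y+\sum_x\phi_x\cdot\sigma_x\Big)\prod_xd\sigma_x,
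\]
where $d\sigma_x$ is the uniform probability measure on the sphere. The diagonal of $I$ contributes only a constant factor. We write $Z(\mathbf h)$ when $\phi_x=h_xe_1$. The following facts hold for every ferromagnet with $N\in\{2,3\}$.

\smallskip
\emph{The Lee--Yang theorem} \cite{SF,DN}; see also \cite{LS}. One has
\begin{equation}\label{e:LY}
Z(\mathbf h)\ne0\qquad\text{if }\Re h_x>0\text{ for all }x.
\end{equation}

\emph{Positivity of moments.} At zero field, odd moments vanish and
\begin{equation}\label{e:pairings}
\av{\sigma^{i_1}_{x_1}\cdots\sigma^{i_{2k}}_{x_{2k}}}
=\sum_{\pi}w_\pi(x_1,\dots,x_{2k})\prod_{\{j,l\}\in\pi}\mathbf 1_{i_j=i_l},\qquad w_\pi\ge0,
\end{equation}
where $\pi$ runs over pairings. To see this, expand the off-diagonal interaction. The spherical integral of a homogeneous polynomial is its Gaussian integral times a positive constant depending only on $N$ and the degree, so Wick's rule applies.

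\smallskip
\emph{The component inequalities} \cite{Dunlop,KPV}. One has
\begin{align}
\av{\sigma_x^1\sigma_y^1}&\ge\av{\sigma^1_x}\av{\sigma^1_y}&&\text{in fields $h_ze_1$ with all }h_z\ge0,\label{e:GKS}\\
\av{\sigma_x^1\sigma_y^1\sigma_u^2\sigma_v^2}&\le\av{\sigma_x^1\sigma_y^1}\av{\sigma_u^2\sigma_v^2}&&\text{at zero field.}\label{e:mixed}
\end{align}

\subsection{Consequences of the product formula}

\begin{lemma}\label{lem:zeros}
Consider a ferromagnet on $\Lambda$.

\textup{(i)} At zero field let $X=\sum_xf_x\sigma^1_x$ with $f\ge0$, and put $U=3\av{X^2}^2-\av{X^4}$. Then $U\ge0$, and for real $\lambda$,
\begin{equation}\label{e:newman}
\frac{\lambda^2}2\av{X^2}-\frac{\lambda^4}{24}U\le\log\av{e^{\lambda X}}\le\frac{\lambda^2}2\av{X^2}.
\end{equation}
Moreover, the event $X^2\ge\av{X^2}/2$ has probability at least $1/12$.

\textup{(ii)} Let $q(h)=|\Lambda|^{-1}\log Z(h,\dots,h)$ and $V(b)=\sup_h(q(h)-h^2/(2b))$. Then $u\mapsto q(\sqrt u)$ is concave, $V$ is continuously differentiable, and $b\mapsto b^2V'(b)$ is nonnegative and convex on $(0,\infty)$.
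\end{lemma}

\begin{proof}
Assume $f\not\equiv0$. The function $z\mapsto\av{e^{zX}}$ is even, entire and of exponential type. By \eqref{e:LY} and Hurwitz's theorem its zeros are imaginary. Hadamard's theorem gives
\[
\av{e^{zX}}=\prod_j(1+z^2/y_j^2),\qquad y_j>0.
\]
Hence $\av{X^2}=2\sum y_j^{-2}$ and $U=12\sum y_j^{-4}$. Now \eqref{e:newman} follows from $x-x^2/2\le\log(1+x)\le x$ for $x\ge0$. The last claim of (i) is the Paley--Zygmund inequality.

For (ii) take $f=1$. Then
\[
\frac d{du}q(\sqrt u)=\frac1{2A(u)},\qquad A(u)=\frac{|\Lambda|}2\Big(\sum_j\frac1{y_j^2+u}\Big)^{-1}.
\]
The function $A$ is strictly increasing and unbounded. With $x_j=(y_j^2+u)^{-1}$, its second derivative has the sign of $(\sum x_j^2)^2-\sum x_j\sum x_j^3\le0$, so it is concave. The supremum defining $V(b)$ is attained at $h^2=u(b)$, where $u(b)=0$ for $b\le A(0)$ and $u(b)=A^{-1}(b)$ otherwise. This function is continuous and convex, and $V'(b)=u(b)/(2b^2)$.
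\end{proof}

Part (i) passes to periodic states. By (ii), $p$ is concave in $h^2$, so $m(\beta,h)/h$ is nonincreasing. Consequently
\begin{equation}\label{e:chi}
m(\beta,h)\le\chi(\beta)h,\qquad \chi(\beta)=\sup_{h>0}\frac{2\,(p(\beta,h)-p(\beta,0))}{h^2}.
\end{equation}

\subsection{Inhomogeneous fields}

The next lemma says that among fields of a given $\ell^2$ norm, a constant one maximizes the partition function.

\begin{lemma}\label{lem:rms}
For a translation invariant ferromagnet on a torus $\Lambda$, and every $\phi:\Lambda\to\R^N$,
\[
\log Z(\phi)\le|\Lambda|\;q\Big(\Big(\frac1{|\Lambda|}\sum_x\|\phi_x\|^2\Big)^{1/2}\Big).
\]
\end{lemma}

\begin{proof}
By \eqref{e:pairings}, $Z(\phi)$ is a series with nonnegative coefficients in the scalar products $\phi_x\cdot\phi_y$. Therefore $Z(\phi)\le Z(\mathbf h)$ with $h_x=\|\phi_x\|$. It suffices to prove that $\log Z(\mathbf h)$ is jointly concave in the variables $h_x^2$. The lemma then follows by averaging over translations.

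Let $m_x=\partial_{h_x}Z/Z$. We first show that $\Re m_x\ge0$ when all $\Re h_y>0$. The function $\psi(z)=\int e^{z\tau^1}d\tau$ has a simple imaginary zero $z_0$, since $\psi(iy)$ is the Bessel function of order zero for $N=2$, and is $\sin y/y$ for $N=3$. Add a spin $\tau$, coupled only to $\sigma_x$ with strength $\varepsilon>0$, and put it in the field $(z_0+\varepsilon w)e_1$ with $\Re w>0$. Integration over $\tau$ produces the factor
\[
\varepsilon\psi'(z_0)(w+\sigma_x^1)+O(\varepsilon^2).
\]
Divide by $\varepsilon\psi'(z_0)$ and let $\varepsilon\to0$. By \eqref{e:LY} and Hurwitz's theorem, the nonconstant function $w\mapsto Z(\mathbf h)(w+m_x)$ has no zero with $\Re w>0$. Hence $\Re m_x\ge0$.

Now let all $h_y$ be real and positive. Put $M_{xy}=\partial_{h_y}m_x$, fix $x$, and let $\epsilon_y$ be the sign of $M_{xy}$. The function
\[
F(\zeta)=m_x\Big(\Big(h_y\frac{1+\epsilon_y\zeta}{1-\epsilon_y\zeta}\Big)_{y\in\Lambda}\Big)
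\]
is holomorphic in the unit disc and has nonnegative real part. Carath\'eodory's inequality $|F'(0)|\le2F(0)$ reads $\sum_y|M_{xy}|h_y\le m_x$. Since $M$ is symmetric, every real vector $z$ satisfies
\[
\sum_{x,y}M_{xy}z_xz_y\le\sum_{x,y}|M_{xy}|\frac{h_y}{h_x}z_x^2\le\sum_x\frac{m_x}{h_x}z_x^2 .
\]
The Hessian of $\log Z$ in the variables $h_x^2$ is $(4h_xh_y)^{-1}(M_{xy}-\mathbf 1_{x=y}m_x/h_x)$. It is thus negative semidefinite, and concavity extends to $h_x\ge0$ by continuity.
\end{proof}

\section{Upper bounds}\label{sec:upper}

In this section we set
\[
\kappa=d/\alpha\in(1,2),\qquad t_0=2^{-\alpha}c_J\beta,
\]
and usually omit $\beta$ from the notation. Let $W$ and $W_n$ be the transforms \eqref{e:W} of $p$ and $p_n$. Since the pressures are $1$-Lipschitz, the suprema can be restricted to $|h|\le2s$. In particular $W_n\to W$ pointwise.

\subsection{Removing one scale of the interaction}

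\begin{proposition}\label{prop:compare}
Let $0<t\le t_0$. For large $n$ there is a ferromagnet on $\Lambda_n$ whose transform $V_n$, as in Lemma~\ref{lem:zeros}, satisfies
\begin{equation}\label{e:compare}
V_n(t+s)\le W_n(s)\le V_n(t+s)+C(t/t_0)^\kappa+o(1)\qquad(n\to\infty)
\end{equation}
for every fixed $s>0$. Here $C$ depends only on $d$ and $N$.
\end{proposition}

\begin{proof}
Let $r=\lfloor2(t_0/t)^{1/\alpha}\rfloor\ge2$, and for $n>2r$ define
\[
K(x)=t\,r^{-d}\prod_{i=1}^d\Big(1-\frac{|x_i|}r\Big)_+ .
\]
Since $t\le c_J\beta r^{-\alpha}$, we have $K(x)\le\beta J(x)$ for $x\ne0$. So $\beta J_n-K$ defines a translation invariant ferromagnet. Denote its partition function, pressure and transform by $\tilde Z$, $q_n$ and $V_n$. The Fourier transform of $K$ is a product of Fej\'er kernels. It satisfies $\hat K(0)=t$ and, with $c$ independent of $r\ge2$,
\begin{equation}\label{e:fejer}
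0\le\frac{\hat K(k)}t=\prod_{i=1}^d\Big(\frac{\sin(rk_i/2)}{r\sin(k_i/2)}\Big)^2\le\prod_{i=1}^d\frac1{1+cr^2k_i^2},\qquad k\in[-\pi,\pi]^d.
\end{equation}

Keeping only the zero mode, we get for every $y\in\R$
\[
\frac12\sum_{x,x'}K(x-x')\,\sigma_x\cdot\sigma_{x'}\ge\frac t{2|\Lambda_n|}\Big(\sum_x\sigma_x^1\Big)^2\ge y\sum_x\sigma_x^1-|\Lambda_n|\frac{y^2}{2t}.
\]
Hence $p_n(h)\ge q_n(h+y)-y^2/(2t)$. Subtracting $h^2/(2s)$ and optimizing over $h$ and $y$ gives the first inequality in \eqref{e:compare}.

For the second, let $\xi$ be a centred Gaussian field on $\Lambda_n$ with $N$ independent components of covariance $K$. Then $\exp(|\Lambda_n|p_n(h))=\E\tilde Z(he_1+\xi)$. With $b=t+s$, Lemma~\ref{lem:rms} gives
\[
\log\tilde Z(\phi)\le|\Lambda_n|V_n(b)+\frac1{2b}\sum_x\|\phi_x\|^2 .
\]
As $\hat K\le t<b$, the resulting Gaussian integral converges, and we obtain
\[
p_n(h)\le V_n(b)+\frac{h^2}{2s}-\frac N{2|\Lambda_n|}\sum_k\log\Big(1-\frac{\hat K(k)}b\Big).
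\]
The last term is a Riemann sum of a continuous function. By \eqref{e:fejer} its limit is at most
\[
\frac{N\,r^{-d}}{2(2\pi)^d}\int_{\R^d}-\log\Big(1-\prod_{i=1}^d\frac1{1+ck_i^2}\Big)\,dk .
\]
This integral is finite: the singularity at the origin is logarithmic, and the product is integrable. Finally, $r^{-d}\le(t/t_0)^\kappa$.
\end{proof}

\subsection{Iteration over scales}

\begin{proposition}\label{prop:W}
For every $\beta_0>0$ there is $C$ such that, for all $\beta\ge\beta_0$ and $s>0$,
\begin{equation}\label{e:Wbound}
W(s)-W(0)\le Cs\big(m^*(\beta)^2+(s/\beta)^{\kappa-1}\big).
\end{equation}
\end{proposition}

\begin{proof}
If $p^*$ is the Legendre transform of $p$, then $W(s)=\sup_{|M|\le1}(sM^2/2-p^*(M))$. Thus $W$ is convex, with slopes in $[0,1/2]$. For $0\le h\le2s$ we have $m^*h\le p(h)-p(0)\le m(\beta,2s)h$, which shows that $W'(0+)=(m^*)^2/2$. The function
\[
D(x)=\frac{W(2xt_0)-W(xt_0)}{xt_0}\qquad(x>0)
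\]
is therefore nondecreasing and bounded by $1/2$, and $D(0+)=(m^*)^2/2$. By convexity $W(s)-W(0)\le sD(s/t_0)$. It is enough to prove
\begin{equation}\label{e:Dgoal}
D(x)\le C\big((m^*)^2+x^{\kappa-1}\big).
\end{equation}

\emph{Step 1: approximate convexity.} We claim that for $0<x\le\theta\le1$,
\begin{equation}\label{e:three}
3D(2x)-2D(x)-D(4x)\le24\,\theta D(4x)+C\theta^{-\kappa}x^{\kappa-1}.
\end{equation}
Put $s=xt_0$, apply Proposition~\ref{prop:compare} with $t=s/\theta\le t_0$, and let $v(b)=V_n'(t+b)\ge0$. By Lemma~\ref{lem:zeros},
\[
3(t+2b)^2v(2b)\le2(t+b)^2v(b)+(t+4b)^2v(4b).
\]
For $s\le b\le2s$ we have $(t+4b)^2/(t+2b)^2\le(1+4\theta)^2\le1+24\theta$. Hence
\[
3v(2b)\le2v(b)+(1+24\theta)v(4b).
\]
Average this over $b\in[s,2s]$. For $j=1,2,4$ the average of $v(jb)$ equals
\[
\frac{V_n(t+2js)-V_n(t+js)}{js}.
\]
By \eqref{e:compare} it differs from $D(jx)$ by at most $C(x/\theta)^\kappa/s+o(1)$. Since $t_0$ is bounded below, letting $n\to\infty$ proves \eqref{e:three}.

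\emph{Step 2: summation.} Set $E(x)=2D(2x)-D(4x)$. The left side of \eqref{e:three} is $E(x)-E(x/2)$, and $E(0+)=(m^*)^2/2$. Let $\varepsilon=(\kappa-1)/(2\kappa)\in(0,1)$. Apply \eqref{e:three} to the pairs $(2^{-j}x,2^{-\varepsilon j}\theta)$, $j\ge0$. By monotonicity of $D$, the right sides are at most
\[
24\cdot2^{-\varepsilon j}\theta D(4x)+C2^{-j(\kappa-1)/2}\theta^{-\kappa}x^{\kappa-1}.
\]
Summing over $j$ gives, with $C_1$ depending only on $\kappa$,
\[
D(2x)\le\frac{1+C_1\theta}2\,D(4x)+\frac{(m^*)^2}4+C\theta^{-\kappa}x^{\kappa-1}\qquad(0<x\le\theta).
\]

\emph{Step 3: contraction.} Because $\kappa<2$, we can fix $\theta$ so small that $(1+C_1\theta)/2<2^{1-\kappa}$. Iterating from $D(4\theta)\le1/2$ gives \eqref{e:Dgoal} at the points $x=2^{2-j}\theta$, $j\ge0$. Monotonicity and boundedness of $D$ extend it to all $x>0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:upper}]
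By convexity of $p$, the definition of $W$ and \eqref{e:Wbound},
\[
h\,m(\beta,h)\le p(2h)-p(0)\le C\big(s(m^*)^2+s^\kappa\big)+2h^2/s .
\]
Take $s=h/\mu$ with $\mu=m^*+h^{1/\delta}$. Since $1/\delta=(\kappa-1)/(\kappa+1)$, we have $h^{\kappa-1}\le\mu^{\kappa+1}$. Each term on the right is then at most $Ch\mu$, which proves \eqref{e:upper}.

Dobrushin's uniqueness criterion gives $\beta_c>0$. To see that $\beta_c<\infty$, put $\bar J=\sum_xJ(x)$ and fix $a>0$. Clearly $p(\beta,0)\le\beta\bar J/2$. Restricting all spins to a small cap around $e_1$ shows that $p(\beta,a\beta)\ge\beta(\bar J/2+a-o(1))$ as $\beta\to\infty$. So $W(a\beta)-W(0)\ge\beta(a/2-o(1))$. If $m^*$ vanished for all $\beta$, then \eqref{e:Wbound} would give $a/2\le Ca^\kappa$ for every $a>0$, which is false.

For $\beta<\beta_c$, \eqref{e:upper} implies
\begin{equation}\label{e:pupper}
p(\beta,h)-p(\beta,0)\le Ch^{2d/(d+\alpha)}\qquad(h>0).
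\end{equation}
By continuity of the pressure this also holds at $\beta_c$. Hence $m^*(\beta_c)=0$.

Finally, let $A\subset\Z^d$ be finite, $|f|\le\mathbf 1_A$ and $h>0$. On a large torus, \eqref{e:pairings} shows that the expectation of $\exp(h\sum f_x\sigma_x^1)$ can only increase when $f$ is replaced by $\mathbf 1_A$. By \eqref{e:GKS}, the magnetization of any site in the field $h\mathbf 1_A$ is at most its value $\partial_hp_n(\beta,h)$ in the uniform field. Integrating in $h$ and passing to the limit, we find for $\beta\le\beta_c$
\begin{equation}\label{e:block}
\log\big\langle e^{h\sum_xf_x\sigma_x^1}\big\rangle\le|A|\,\big(p(\beta,h)-p(\beta,0)\big)\le C|A|\,h^{2d/(d+\alpha)}.
\end{equation}
This gives \eqref{e:laplace}. The bound is inherited by limits in law, and its exponent is less than $2$, so no such limit is a nondegenerate Gaussian.
\end{proof}

\section{Ward identity and lower bounds}

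For a function $a$ on the torus, let
\[
\mathcal D_a=\sum_xa_x\Big(\sigma_x^1\frac\partial{\partial\sigma_x^2}-\sigma_x^2\frac\partial{\partial\sigma_x^1}\Big).
\]
This vector field rotates $\sigma_x$ with angular velocity $a_x$, so it preserves $\prod_xd\sigma_x$. Writing the zero-field Gibbs weight as $e^{H}$, we have for smooth $F$ the Ward identity
\begin{equation}\label{e:Ward}
\av{\mathcal D_aF}_n=-\av{F\,\mathcal D_aH}_n,\qquad
\mathcal D_aH=\frac\beta2\sum_{x,y}J_n(x-y)(a_x-a_y)(\sigma^1_x\sigma_y^2-\sigma_x^2\sigma_y^1).
\end{equation}
Here $\av\cdot_n$ is the torus measure, and we denote its two-point function by $G_n$.

Set $\alpha_*=\min\{\alpha,1\}$, and note that \eqref{e:J} excludes $\alpha=1$. Since $G\ge0$,
\begin{equation}\label{e:var}
2^{-d}R^d\chi_{R/2}\le\av{S_R^2}\le R^d\chi_R .
\end{equation}

\begin{lemma}\label{lem:simon}
In every periodic state, $\chi_R\ge c\min\{(1+R)^{\alpha_*},\chi(\beta)\}$ for all $R\ge0$.
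\end{lemma}

\begin{proof}
Let $B$ be a finite set containing $0$, and let $z\in\Lambda_n\setminus B$. Apply \eqref{e:Ward} with $a=\mathbf 1_B$ and $F=\sigma_0^2\sigma_z^1$. By \eqref{e:pairings} and \eqref{e:mixed},
\begin{align*}
G_n(z)&=\beta\sum_{u\in B,\,v\notin B}J_n(u-v)\big\langle\sigma_0^2\sigma_z^1(\sigma_u^2\sigma_v^1-\sigma_u^1\sigma_v^2)\big\rangle_n\\
&\le\beta\sum_{u\in B,\,v\notin B}J_n(u-v)\,G_n(u)\,G_n(z-v).
\end{align*}
Let $\varphi(B)=\beta\sum_{u\in B,v\notin B}J(u-v)G(u)$, and suppose that $\varphi(B)\le1/2$. Sum the last inequality over $z$. Along the subsequence defining the state we obtain $\limsup_n\sum_zG_n(z)\le2\sum_{u\in B}G(u)$. By \eqref{e:newman}, $p_n(\beta,h)-p_n(\beta,0)\le\frac{h^2}2\sum_zG_n(z)$. So \eqref{e:chi} gives
\[
\chi(\beta)\le2\sum_{u\in B}G(u).
\]

We may assume that $R$ is an integer. For $|u|\le k$ we have $\sum_{|v|>k}J(u-v)\le C(k-|u|+1)^{-\alpha}$. Hence
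\[
\frac1{R+1}\sum_{k=0}^R\varphi\big(\{|u|\le k\}\big)\le\frac{C\chi_R}{R+1}\sum_{j=1}^{R+1}j^{-\alpha}\le C\chi_R(1+R)^{-\alpha_*}.
\]
Either the right side exceeds $1/2$, or $\chi(\beta)\le2\chi_R$.
\end{proof}

\begin{proposition}\label{prop:lower}
For $0<h\le1$,
\begin{equation}\label{e:plower}
p(\beta,h)-p(\beta,0)\ge c\min\big\{h^{2d/(d+\alpha_*)},\ \chi(\beta)h^2\big\}.
\end{equation}
Moreover, $\chi(\beta_c)=\infty$.
\end{proposition}

\begin{proof}
Suppose that $A\subset\Lambda_n$ contains $k$ disjoint cubes of side $r$, and let $S^{(1)},\dots,S^{(k)}$ be the sums of $\sigma^1_x$ over these cubes. Positivity of moments and Jensen's inequality give
\[
\log\big\langle e^{h\sum_{x\in A}\sigma^1_x}\big\rangle_n\ge\log\Big\langle\prod_{j=1}^k\cosh(hS^{(j)})\Big\rangle_n\ge k\,\av{\log\cosh(hS_r)}_n .
\]
By the last claim of Lemma~\ref{lem:zeros}(i), it follows that
\begin{equation}\label{e:cubes}
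\log\big\langle e^{h\sum_{x\in A}\sigma^1_x}\big\rangle_n\ge ck\min\{1,h^2\av{S_r^2}_n\}.
\end{equation}
Take $A=\Lambda_n$ and pass to a periodic state. By \eqref{e:var} and Lemma~\ref{lem:simon},
\[
p(\beta,h)-p(\beta,0)\ge c\min\{r^{-d},\ h^2r^{\alpha_*},\ h^2\chi(\beta)\}.
\]
The choice $r=\lceil h^{-2/(d+\alpha_*)}\rceil$ proves \eqref{e:plower}.

There are values of $\beta$ arbitrarily close to $\beta_c$ with $m^*(\beta)>0$. For them $\chi(\beta)=\infty$, so $p(\beta,h)-p(\beta,0)\ge ch^{2d/(d+\alpha_*)}$. This bound passes to $\beta_c$ by continuity, and \eqref{e:chi} yields $\chi(\beta_c)=\infty$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:chain}]
Here $\alpha_*=\alpha$. The lower bound in \eqref{e:eos} follows from \eqref{e:plower}, since $m\ge m^*$ and $hm\ge p(\beta,h)-p(\beta,0)$. The upper bound follows from \eqref{e:upper} and \eqref{e:chi}, because $\chi=\infty$ whenever $m^*>0$.

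Now let $\beta=\beta_c$, so that $m^*=0$ and $\chi=\infty$. The first estimate in \eqref{e:exponents} is a case of \eqref{e:eos}. Taking $\lambda=\pm1$ in \eqref{e:laplace} bounds $\av{X_R^2}$ from above. Together with \eqref{e:var} and Lemma~\ref{lem:simon}, this gives $\chi_R\asymp R^\alpha$ and $\av{X_R^2}\asymp1$.

The upper bound on the Laplace transform is \eqref{e:laplace}. For the lower bound use \eqref{e:cubes} with $A=\{0,\dots,R-1\}$, $h=\lambda R^{-(1+\alpha)/2}\le1$ and $r=\lceil h^{-2/(1+\alpha)}\rceil\le R$. Then $h^2\av{S_r^2}\ge c$, and $k=\lfloor R/r\rfloor\ge\lambda^{2/(1+\alpha)}/4$.

Finally, \eqref{e:newman} and \eqref{e:laplace} give, for every $\lambda>0$,
\[
\frac{\lambda^4}{24}\big(3\av{X_R^2}^2-\av{X_R^4}\big)\ge c\lambda^2-C\lambda^{2/(1+\alpha)}.
\]
A large fixed $\lambda$ proves \eqref{e:binder}. By \eqref{e:laplace} all moments of $X_R$ are bounded, so \eqref{e:binder} passes to limit points.
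\end{proof}

\section{Sharpness for the XY chain}\label{sec:sharp}

In an intermediate phase, $\chi_R$ would be of order $R^\alpha$ throughout an interval of temperatures. We show that increasing $\beta$ would nevertheless multiply it by a positive power of $R$.

Write $\sigma_x=(\cos\theta_x,\sin\theta_x)$. Orient each pair $e=\{u,v\}$ of distinct sites of $\Lambda_n$ arbitrarily. Put $J_e=J_n(u-v)$, and write $f_e=f_u-f_v$ and $f_{0y}=f_0-f_y$ for any function $f$.

\begin{lemma}\label{lem:replica}
Let $A\subset\Lambda_n$, and let $a$ be a real function that vanishes on $A$. Define
\[
F_n(\beta)=\sum_{y\in A}\av{\cos\theta_{0y}}_n,\qquad
Q_n(\beta)=\sum_{y\in A}\sum_eJ_e\,a_e^2\,\av{\cos\theta_{0y}\cos\theta_e}_n .
\]
Then $F_n'\ge0$ and $a_0^2F_n^2\le2\beta^2F_n'Q_n$.
\end{lemma}

\begin{proof}
Parametrize two independent replicas by $\theta=\phi+\psi$ and $\theta'=\phi-\psi$. This map preserves Haar measure, and $(\phi,\psi)$ has weight $\exp(2\beta\sum_eJ_e\cos\phi_e\cos\psi_e)$. Expanding the exponential shows that the bilinear form $[f,g]=\E f(\phi)g(\psi)$ is symmetric and positive semidefinite.

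Let $v_{y,e}=\sin\phi_{0y}\sin\phi_e$ and $w_{y,e}=\cos\phi_{0y}\cos\phi_e$. The addition formulas give
\begin{align*}
2[v_{y,e},v_{y,e}]&=\av{\cos\theta_{0y}\cos\theta_e}_n-\av{\cos\theta_{0y}}_n\av{\cos\theta_e}_n,\\
2[w_{y,e},w_{y,e}]&=\av{\cos\theta_{0y}\cos\theta_e}_n+\av{\cos\theta_{0y}}_n\av{\cos\theta_e}_n .
\end{align*}
Thus $F_n'=2\sum_{y,e}J_e[v_{y,e},v_{y,e}]\ge0$, and $[w_{y,e},w_{y,e}]\le\av{\cos\theta_{0y}\cos\theta_e}_n$.

Apply the vector field $\sum_xa_x\partial_{\phi_x}$ to $\sin\phi_{0y}\cos\psi_{0y}$ and integrate by parts. Since $\E\cos\phi_{0y}\cos\psi_{0y}=\av{\cos\theta_{0y}}_n$, we get the Ward identity
\[
a_{0y}\av{\cos\theta_{0y}}_n=2\beta\sum_eJ_e\,a_e\,[v_{y,e},w_{y,e}].
\]
Sum over $y\in A$ and use the Cauchy--Schwarz inequality.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:sharp}]
Suppose that $\chi(\beta_1)=\infty$ for some $0<\beta_1<\beta_c$. Below, constants are uniform in $\beta\in[\beta_1,\beta_c]$. Our earlier estimates hold in every periodic state. For fixed $\beta$ and fixed lengths, they therefore hold on all sufficiently large tori, after adjusting the constants.

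By \eqref{e:laplace}, $\av{S_\ell^2}_n\le C\ell^{1+\alpha}$. Positivity of $G_n$ and the Cauchy--Schwarz inequality then give, for any interval $I$ of $\ell$ sites, wherever it is located,
\begin{equation}\label{e:interval}
\sum_{y\in I}G_n(y)\le\frac1\ell\sum_{x\in[0,\ell)}\ \sum_{y\in I+[0,\ell)}G_n(y-x)\le\frac1\ell\big(\av{S_\ell^2}_n\av{S_{2\ell}^2}_n\big)^{1/2}\le C\ell^\alpha .
\end{equation}
Let $R=2^k$ with $k\ge1$. We apply Lemma~\ref{lem:replica} with
\[
A=\{y:R<y\le LR\},\qquad a_x=\big(k-\log_2\max\{1,|x|\}\big)_+ .
\]
Then $F_n=\sum_{R<|y|\le LR}G_n(y)$. By Lemma~\ref{lem:simon} and \eqref{e:interval}, we can fix an integer $L$, independent of $k$, such that for large $n$
\begin{equation}\label{e:pinned}
R^\alpha\le F_n(\beta_1)\le F_n(\beta)\le F_n(\beta_c)\le CR^\alpha .
\end{equation}

We next bound $Q_n$. For four points, the weights $w_\pi$ in \eqref{e:pairings} are the mixed correlations estimated in \eqref{e:mixed}. Hence, for $e=\{u,v\}$,
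\[
\av{\cos\theta_{0y}\cos\theta_e}_n\le4G_n(y)G_n(u-v)+2G_n(u)G_n(y-v)+2G_n(v)G_n(y-u).
\]
Summing over $y\in A$ with \eqref{e:interval} gives
\[
Q_n\le CR^\alpha\sum_{u,v}J_n(u-v)(a_u-a_v)^2\big(G_n(u-v)+G_n(u)\big).
\]
The profile $a$ satisfies $\sum_ua_u^2\le CR$, and its increments are bounded by those of $\log_2\max\{1,|x|\}$. Comparing sums with integrals, we find
\[
\sum_u(a_{u+z}-a_u)^2\le C\min\{|z|,R\},\qquad
\sum_vJ_n(z-v)(a_z-a_v)^2\le C\frac{\min\{1+|z|,R\}}{(1+|z|)^{1+\alpha}}.
\]
In both estimates we use the logarithmic bound for $|z|\le2R$ and the $\ell^2$ bound for $|z|>2R$. Therefore
\[
Q_n\le CR^\alpha\sum_zG_n(z)\frac{\min\{1+|z|,R\}}{(1+|z|)^{1+\alpha}}\le CkR^\alpha .
\]
Indeed, by \eqref{e:interval} each dyadic shell inside $[-R,R]$ contributes at most $C$ to the sum, and the shell $jR<|z|\le(j+1)R$ contributes at most $Cj^{-1-\alpha}$.

Lemma~\ref{lem:replica} and \eqref{e:pinned} now give $\liminf_n(\log F_n)'(\beta)\ge ck$ for every $\beta\in[\beta_1,\beta_c]$. By Fatou's lemma and \eqref{e:pinned}, $ck(\beta_c-\beta_1)\le\log C$. This fails for large $k$.
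\end{proof}

\section{Non-Gaussianity in two dimensions}

The case $\Delta\le1-\alpha/2$ of Theorem~\ref{theo:plane} will follow from \eqref{e:block}. For larger $\Delta$, a smooth macroscopic gauge transformation has bounded cost. We first show that a Gaussian field with $\Delta<1$ cannot have this property.

Let $\phi^1,\phi^2$ be independent copies of a centred stationary Gaussian generalized field on $\R^2$. Extend them linearly to complex Schwartz functions. Let $\nu$ be the spectral measure, so that
\[
(f,g):=\E\,\phi^1(f)\phi^1(\bar g)=\int\hat f\,\overline{\hat g}\,d\nu,\qquad \hat f(\xi)=\int f(x)e^{-i\xi\cdot x}dx .
\]
For a complex Schwartz function $a$, let $\mathcal D_a$ be the derivation on polynomials in these fields defined by $\mathcal D_a\phi^1(f)=-\phi^2(af)$ and $\mathcal D_a\phi^2(f)=\phi^1(af)$.

\begin{lemma}\label{lem:gauss}
Suppose that $\nu(\{|\xi|\le\rho\})\le C\rho^{2\Delta}$ for all $\rho\ge1$, where $\Delta<1$. Suppose also that for every $a$ there is $C_a<\infty$ such that
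\begin{equation}\label{e:fisher}
|\E\,\mathcal D_aF|^2\le C_a\,\E|F|^2
\end{equation}
for all quadratic polynomials $F$. Then $\nu=0$.
\end{lemma}

\begin{proof}
Assume that $\nu\ne0$, and pick $\xi_0$ in its support. Choose a smooth function $0\le w\le1$ supported in $\{|\xi|<1/2\}$, with $w(0)=1$. For $\xi\in\xi_0+\Z^2$ define
\[
\hat f_\xi=w(\cdot-\xi),\qquad \mu(\xi)=\int w(\cdot-\xi)\,d\nu .
\]
The $f_\xi$ are orthogonal for $(\cdot,\cdot)$, we have $(f_\xi,f_\xi)\le\mu(\xi)$, and $\mu(\xi_0)>0$.

Take a real Schwartz function $b$ whose Fourier transform equals $(2\pi)^2/\int w$ on $\{|\xi|\le1\}$. Let $e$ be a coordinate vector and $a(x)=\exp(ie\cdot x)\,b(x)$. Then $\widehat{af_\xi}=1$ on the support of $\hat f_{\xi+e}$, and $\widehat{\bar af_{\xi+e}}=1$ on the support of $\hat f_\xi$. For finitely supported real coefficients $c_\xi$, put
\[
F=\sum_\xi c_\xi\,\phi^1(f_\xi)\,\phi^2(\overline{f_{\xi+e}}).
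\]
We obtain
\[
\E\,\mathcal D_aF=\sum_\xi c_\xi\big((f_\xi,\bar af_{\xi+e})-(af_\xi,f_{\xi+e})\big)=\sum_\xi c_\xi\big(\mu(\xi)-\mu(\xi+e)\big).
\]
Independence and orthogonality give $\E|F|^2\le\sum_\xi c_\xi^2\,\mu(\xi)\mu(\xi+e)$.

With a single nonzero coefficient, \eqref{e:fisher} shows that if one of $\mu(\xi)$ and $\mu(\xi+e)$ vanishes, then both do. So $\mu>0$ everywhere. Optimizing over the coefficients, and using $(\log x-\log y)^2\le(x-y)^2/(xy)$, we find
\[
\sum_\xi\big(\log\mu(\xi+e)-\log\mu(\xi)\big)^2\le\sum_\xi\frac{(\mu(\xi+e)-\mu(\xi))^2}{\mu(\xi)\mu(\xi+e)}\le C_a .
\]
This holds for both coordinate vectors. Hence $\log\mu$ has finite Dirichlet energy on the square lattice. The effective resistance between two sites of $\Z^2$ at distance $\rho$ is at most $C\log(2+\rho)$. Consequently
\[
\mu(\xi)\ge\mu(\xi_0)\exp\Big(-C\sqrt{\log(2+|\xi-\xi_0|)}\Big).
\]
Thus $\nu(\{|\xi|\le\rho+1\})\ge\sum_{|\xi|\le\rho}\mu(\xi)\ge\rho^{2-o(1)}$, which contradicts $\Delta<1$.
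\end{proof}

\begin{proof}[Proof of Theorem~\ref{theo:plane}]
Suppose that $\Phi_R$ converges to a nonzero Gaussian family $\phi$.

\emph{Step 1: moments and scaling.} Choose a nonnegative $f\in C_c^\infty$ with $f\ge1$ on $[0,1]^2$. Tightness of $\Phi^1_R(f)$ and the last claim of Lemma~\ref{lem:zeros}(i) show that its variance is bounded. Since $G\ge0$, it follows with \eqref{e:var} that
\begin{equation}\label{e:Dvar}
\av{S_{\lceil R\rceil}^2}\le CR^{4-2\Delta},\qquad\chi_R\le CR^{2-2\Delta}.
\end{equation}
By \eqref{e:newman}, all moments of $R^{\Delta-2}S_{\lceil R\rceil}$ are bounded. Positivity of moments and Minkowski's inequality then give, for every real Schwartz function $f$ and every $k\ge1$,
\[
\av{\Phi^i_R(f)^{2k}}^{1/(2k)}\le C_k\sum_{j\in\Z^2}\ \sup_{j+[0,1]^2}|f| .
\]
So all moments converge, and the limiting covariance is continuous on Schwartz space. The same bound upgrades invariance under lattice translations to invariance of the limit under all translations. By $O(N)$ symmetry, the components of $\phi$ are centred, uncorrelated and identically distributed. Being jointly Gaussian, they are independent. Let $\nu\ne0$ be their spectral measure.

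The identity $\Phi^1_R(f(\rho\,\cdot))=\rho^{\Delta-2}\Phi^1_{R/\rho}(f)$ gives
\[
\int|\hat f(\xi/\rho)|^2\,\nu(d\xi)=\rho^{2\Delta}\int|\hat f|^2\,d\nu .
\]
Hence $\nu(\{|\xi|\le\rho\})\le C\rho^{2\Delta}$.

\emph{Step 2: the range of $\Delta$.} By Lemma~\ref{lem:simon} and Proposition~\ref{prop:lower}, $\chi_R\to\infty$. So \eqref{e:Dvar} forces $\Delta<1$. If $\Delta\le1-\alpha/2$, then \eqref{e:block} gives
\[
\log\E e^{\lambda\phi^1(f)}\le C_f|\lambda|^{4/(2+\alpha)}
\]
for all real $f\in C_c^\infty$. The Gaussian variable $\phi^1(f)$ must then vanish, and $\nu=0$ by continuity. Therefore $1-\alpha/2<\Delta<1$. In particular, by \eqref{e:Dvar},
\begin{equation}\label{e:stiff}
\sum_zJ(z)G(z)|z|^2\le C\sum_{j\ge0}2^{-j\alpha}\chi_{2^j}<\infty .
\end{equation}

\emph{Step 3: the cost of a gauge transformation.} The identity \eqref{e:Ward} extends linearly to complex $a$. Applying it to $\mathcal D_{\bar a}H$ gives
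\[
\av{|\mathcal D_aH|^2}_n=-\av{\mathcal D_a\mathcal D_{\bar a}H}_n=\beta\sum_{x,y}J_n(x-y)G_n(x-y)|a_x-a_y|^2 .
\]
Use the Cauchy--Schwarz inequality in \eqref{e:Ward} and pass to the periodic state:
\begin{equation}\label{e:Bog}
|\av{\mathcal D_aF}|^2\le\beta\av{|F|^2}\sum_{x,y}J(x-y)G(x-y)|a_x-a_y|^2 .
\end{equation}
This holds first for finitely supported $a$ and local polynomials $F$. Since the spins are bounded and $J$ is summable, it extends to summable $a$ and to polynomials in linear forms with summable coefficients.

Now take $a_x=a(x/R)$ for a Schwartz function $a$. In two dimensions, $\sum_x|a_{x+e}-a_x|^2\le C_a$ for each coordinate vector $e$, uniformly in $R\ge1$. The triangle inequality in $\ell^2$ gives $\sum_x|a_{x+z}-a_x|^2\le4C_a|z|^2$. By \eqref{e:stiff}, the sum in \eqref{e:Bog} is bounded uniformly in $R$.

For this choice, $\mathcal D_a\Phi_R^1(f)=-\Phi^2_R(af)$ and $\mathcal D_a\Phi_R^2(f)=\Phi^1_R(af)$. Apply \eqref{e:Bog} to a fixed quadratic polynomial in these fields and let $R\to\infty$. Convergence of moments yields \eqref{e:fisher}. Lemma~\ref{lem:gauss} then gives $\nu=0$, a contradiction.
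\end{proof}

\section{Discussions}

\subsection{Higher dimensions}

For $d\ge2$ we have proved only one side of \eqref{e:FMN}. Lemma~\ref{lem:simon} gives $\chi_R\ge cR$ there, rather than $cR^\alpha$. If $\chi_R\ge cR^\alpha$ holds in a critical periodic state, then \eqref{e:cubes} and the proof of Theorem~\ref{theo:chain} give $m(\beta_c,h)\asymp h^{1/\delta}$ and \eqref{e:binder}. Thus in every dimension the predicted value of $\delta$ and non-Gaussianity follow from the predicted lower bound on the two-point function. Proving that bound up to the crossover remains open.

Theorem~\ref{theo:plane} concerns normalizations by a pure power, and does not address logarithmic corrections. Its proof does not extend to $d=3$, where the sum in \eqref{e:Bog} grows at least linearly in $R$.

\subsection{More components}

The proof of \eqref{e:upper} uses the restriction $N\le3$ only through \eqref{e:LY}. For general $N$, the function $\psi$ in Lemma~\ref{lem:rms} is a Bessel function times a power, and it still has simple imaginary zeros. So \eqref{e:upper} holds for every $N$ for which \eqref{e:LY} holds; a Lee--Yang theorem for all $N$ appears in the recent preprint \cite{Sun}. Our other results also use \eqref{e:GKS} and \eqref{e:mixed}. Theorem~\ref{theo:sharp} relies on the duplicated angles, and we do not prove it for the Heisenberg chain.

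\end{document}
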